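\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{{\bf A}}
\newcommand{\B}{{\bf B}}
\newcommand{\Lc}{L^{\rm cl}}

\begin{document}

\title[The critical Lieb--Thirring exponent]
{The critical Lieb--Thirring exponent for differential operators of higher order is less than $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the operator $H=i^{-N}\partial^N-V$ in $L^2(\R)$, where $N\ge4$ is even and $V\ge0$. We prove that the Lieb--Thirring inequality for $H$ holds with the semiclassical constant for all exponents $\gamma\ge\gamma_N$. The number $\gamma_N$ is strictly less than $3/2$, which is the exact threshold for the Schr\"odinger operator. We also obtain a positive remainder in this inequality and an explicit lower bound for the threshold. The proof relies on estimates of the perturbation determinant, from below on the continuous spectrum and from above in the complex plane.
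\end{abstract}

\maketitle

\section{Introduction}

{\bf 1.1.}
Let $N=2n$ be even. In the space $L^2(\R)$, consider the operator
\begin{equation}
H=H_0-V(x),\qquad H_0=i^{-N}\partial^N,\qquad V\ge0,
\label{H}
\end{equation}
and denote by $\lambda_j$ its negative eigenvalues, counted with multiplicity. We are interested in the exponents $\gamma$ for which the inequality
\begin{equation}
\sum_j|\lambda_j|^\gamma\le \Lc_\gamma\int_\R V^{\gamma+1/N}dx
\label{LT}
\end{equation}
holds for all $V$ with the semiclassical constant
\[
\Lc_\gamma=\frac1{2\pi}\int_{-1}^1(1-\xi^N)^\gamma d\xi
=\frac{\Gamma(\gamma+1)\Gamma(1+1/N)}{\pi\,\Gamma(\gamma+1+1/N)} .
\]
The Weyl asymptotics shows that no smaller constant is possible. By an argument of M.~Aizenman and E.~H.~Lieb \cite{AL}, these exponents fill a half-line. We call its endpoint the \emph{critical exponent} and denote it by $\gamma_c(N)$.

E.~H.~Lieb and W.~Thirring \cite{LT} derived \eqref{LT} for $N=2$ and $\gamma=3/2$ from a trace identity of V.~S.~Buslaev, L.~D.~Faddeev and V.~E.~Zakharov \cite{BF,ZF}. This is the best possible exponent: $\gamma_c(2)=3/2$. Their result was carried over to all dimensions by A.~Laptev and T.~Weidl \cite{LW}. The sharp constants for $N=2$ and $1/2<\gamma<3/2$ were recently found in \cite{RS} (for $\gamma=1$) and \cite{OA}.

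Much less is known for $N\ge4$. J.~\"Ostensson obtained a trace identity for $N=4$ and $\gamma=7/4$ which contains the constant $\Lc_{7/4}$. Whether \eqref{LT} is true in this case was left open; see the paper \cite{FO} by C.~F\"orster and J.~\"Ostensson, where bounds with larger constants are proved. A recent theorem of R.~Kumar and R.~Meka \cite{KM} compares $\Tr f(A+B)$, for Hermitian matrices, with its classical counterpart. It requires convexity of $f''$, which the function $f(t)=t_-^\gamma$ has only for $\gamma\ge3$.

\medskip

{\bf 1.2.}
We show that for operators of higher order the semiclassical range is strictly larger than for the Schr\"odinger operator. Put $V_\lambda=\min\{V,\lambda\}$ and
\[
\omega(\lambda)=\sup_{0\le t\le\lambda^{-1/N}}\int_\R|V_\lambda(x+t)-V_\lambda(x)|^2dx,
\qquad
\mathcal E_\gamma(V)=\int_0^\infty\lambda^{\gamma-3+1/N}\omega(\lambda)\,d\lambda .
\]
Our main result is the following.

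\begin{theorem}\label{main}
For every even $N\ge4$, there exists $\gamma_N<3/2$ such that \eqref{LT} holds for all $\gamma\ge\gamma_N$ and all nonnegative $V\in L^{\gamma+1/N}(\R)$. Moreover, there exists $c_N>0$ such that
\begin{equation}
\sum_j|\lambda_j|^\gamma+c_N\,\mathcal E_\gamma(V)\le \Lc_\gamma\int_\R V^{\gamma+1/N}dx,
\qquad \gamma_N\le\gamma\le3/2 .
\label{LTr}
\end{equation}
\end{theorem}

In particular, the question about $N=4$, $\gamma=7/4$ has an affirmative answer. Note that $\mathcal E_\gamma(V)>0$ unless $V=0$. So there is no analogue of the reflectionless potentials, which turn \eqref{LT} into an equality for $N=2$, $\gamma=3/2$.

The critical exponent can also be estimated from below.

\begin{theorem}\label{lower}
For every even $N\ge2$, the equation
\begin{equation}
\int_{-1}^1\frac{(1-\xi^N)^{\gamma-1}}{(2+\xi)^N-\xi^N}\,d\xi
=\frac{\Gamma(\gamma)\Gamma(1+1/N)}{\Gamma(\gamma-1+1/N)}
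\label{star}
\end{equation}
has a unique root $\gamma_*(N)>1$, and \eqref{LT} fails for $\gamma<\gamma_*(N)$. One has $\gamma_*(2)=3/2$ and $\gamma_*(4)>13/10$.
\end{theorem}

Thus $1<\gamma_*(N)\le\gamma_c(N)<3/2$ for all even $N\ge4$. For example,
\[
1.3<\gamma_c(4)<1.5 .
\]
We do not determine $\gamma_c(N)$ exactly. Our value of $\gamma_N$ depends on constants that we do not compute, and we do not know whether $\gamma_c(N)=\gamma_*(N)$. The method uses that $V$ is a scalar function of one variable.

\medskip

{\bf 1.3.}
Our starting point is the theorem of J.~\"Ostensson and D.~R.~Yafaev \cite{OY} which identifies the perturbation determinant $D(z)$ with a normalized Wronskian. Let $\Phi(z)$ be the difference between $\log D(z)$ and its phase space approximation. For $1<\gamma<3/2$, the difference between the two sides of \eqref{LT} is a positive multiple of
\begin{equation}
|\sin\pi\gamma|\int_0^\infty\lambda^{\gamma-1}\Re\Phi(\lambda+i0)\,d\lambda
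-|\cos\pi\gamma|\int_0^\infty r^{\gamma-1}\Re\Phi(re^{i\pi/(2\gamma)})\,dr .
\label{two}
\end{equation}
We show that $\Re\Phi(\lambda+i0)$ is nonnegative and, if $N\ge4$, controls the oscillation of $V$. On the other hand, the second integral in \eqref{two} is bounded from above by the same oscillation. Hence the first term dominates when $\gamma$ is close to $3/2$.

The paper is organized as follows. Section~2 contains formulas for minors of the Wronskian matrix. The lower bound for $\Re\Phi$ is proved in Section~3, and the trace identities are derived in Section~4. They also yield a sharp reverse inequality for $\gamma=1/2$. The upper bound is obtained in Section~5. Theorems \ref{main} and \ref{lower} are proved in Section~6.

\medskip

{\bf 1.4.}
Several tools used below are well known. Positivity of the systems satisfied by minors goes back to the theory of totally positive differential systems \cite{Sw}; for cyclic systems see \cite{BSZM}. The use of the inequality of arithmetic and geometric means for positive matrices is in the spirit of J.~F.~C.~Kingman's paper \cite{Ki}. The contour integration is that of \cite{BF,ZF}. Theorem~\ref{lower} expresses the Peierls instability. Periodic potentials were studied in the Lieb--Thirring problem for $N=2$ by R.~L.~Frank, D.~Gontier and M.~Lewin \cite{FGL}.

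\section{Minors of the Wronskian matrix}

In Sections 2--5 we assume that $N=2n\ge4$ and that $V\ge0$ is bounded and has compact support. We write $x\ll0$ (or $x\gg0$) for points to the left (or to the right) of the supports of all coefficients involved. The letters $C$, $c$ denote positive constants depending on $N$ only.

\medskip

{\bf 2.1.}
Fix $m$ with $1\le m\le N-1$. Let $S$ run over the $m$-element subsets of $\{0,\dots,N-1\}$, whose elements we regard as residues modulo $N$. We write $S\to S'$, and call this a \emph{step}, if $S'$ is obtained from $S$ by replacing one element $s$ with $s+1\notin S$. The step is \emph{closing} if $s=N-1$.

Let $\A$ be the matrix whose entry $A_{S,S'}$ equals $1$ if $S\to S'$ and $0$ otherwise. The matrix $\B$ is defined in the same way with closing steps only. Let $\nu$ be the diagonal matrix with entries $\nu(S)=\sum_{s\in S}s$.

Suppose that $u_1,\dots,u_m$ solve the equation
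\begin{equation}
u^{(N)}=(-1)^{m-1}q(x)u .
\label{ode}
\end{equation}
Put $y_S=\det\big(u_j^{(s)}\big)_{s\in S,\,1\le j\le m}$, where the rows are ordered increasingly, and differentiate this determinant row by row. The derivative of the row $s=N-1$ is $(-1)^{m-1}q$ times the row $s=0$. Moving it to the top produces another factor $(-1)^{m-1}$. Therefore the vector ${\bf y}=(y_S)$ satisfies
\begin{equation}
{\bf y}'=\big(\A+(q-1)\B\big){\bf y}.
\label{sys}
\end{equation}
A closing step decreases $\nu(S)$ by $N-1$, and any other step increases it by $1$. Hence, for every number $\kappa\ne0$,
\begin{equation}
\kappa^{-\nu}\big(\A+(q-1)\B\big)\kappa^{\nu}=\kappa\A+(q-\kappa^N)\kappa^{1-N}\B .
\label{gauge}
\end{equation}

\begin{lemma}\label{alg}
The matrix $\A$ is normal, and its eigenvalues are the sums of $m$ distinct roots of the equation $\eta^N=(-1)^{m-1}$. The roots $e^{i\pi l/N}$, where $l=1-m,3-m,\dots,m-1$, give the eigenvalue
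\[
\sigma_m=\frac{\sin(\pi m/N)}{\sin(\pi/N)} .
\]
The corresponding unit eigenvector $\varphi$ has positive components $\varphi_S$, and
\begin{equation}
\A\varphi=\A^*\varphi=\sigma_m\varphi,\qquad \langle\B\varphi,\varphi\rangle=\sigma_m/N .
\label{perron}
\end{equation}
\end{lemma}

\begin{proof}
For a set $J$ of $m$ roots, let ${\bf e}_J$ be the vector with components $\det(\eta^s)_{s\in S,\,\eta\in J}$. Applying \eqref{sys} with $q=1$ to the functions $e^{\eta x}$, we see that $\A{\bf e}_J=\big(\sum_{\eta\in J}\eta\big){\bf e}_J$. The vectors $(1,\eta,\dots,\eta^{N-1})$ are pairwise orthogonal. By the Cauchy--Binet formula, the ${\bf e}_J$ form an orthogonal basis, so that $\A$ is normal.

For the indicated roots, Vandermonde's formula shows that ${\bf e}_J$ is proportional to the vector with components
\[
\prod_{s,s'\in S,\ s<s'}\sin\frac{\pi(s'-s)}N>0 .
\]
Up to a constant, this is a product of chord lengths of a regular $N$-gon. So it is invariant under the rotation $s\mapsto s+1$. It follows that, in the sum $\sigma_m=\sum_{S\to S'}\varphi_S\varphi_{S'}$, the steps moving a given element $s$ contribute the same amount for every $s$. This gives the last relation in \eqref{perron}.
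\end{proof}

\medskip

{\bf 2.2.}
For $\Im z>0$, let $\varkappa(z)=(-z)^{1/N}$ be the principal branch. We extend it to the real axis by continuity; all functions of real $z$ below are limits from the upper half-plane. Put
\[
\eta_j=e^{i\pi(2j-n-1)/N},\qquad \zeta_j=\varkappa(z)\eta_j,\qquad j=1,\dots,N .
\]
Then $\zeta_j^N=(-1)^nz$. If $\Im z>0$, then $\Re\zeta_j>0$ exactly for $j\le n$. Let $u_j$ be the solution of the equation
\begin{equation}
u^{(N)}=(-1)^n(z+V)u,
\label{eig}
\end{equation}
that is, of $Hu=zu$, such that
\[
u_j(x)=e^{\zeta_jx}\quad\text{for }x\ll0,\qquad
u_j(x)=\sum_{l=1}^Nt_{jl}e^{\zeta_lx}\quad\text{for }x\gg0 .
\]
According to \cite[Proposition~2.4 and Theorem~6.4]{OY}, we have
\begin{equation}
D(z):=\Det\big(I-V(H_0-z)^{-1}\big)=\det(t_{jl})_{j,l=1}^n,\qquad\Im z>0 .
\label{OY}
\end{equation}
The right-hand side is an entire function of $\varkappa$ divided by a power of $\varkappa$. Thus \eqref{OY} defines $D(z)$ also for real $z\neq0$.

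Equation \eqref{eig} has the form \eqref{ode} for two neighbouring values of $m$. We use both of them:
\begin{itemize}
\item[(a)] $m=n$, \ $q=-z-V$, \ $\kappa_0=\varkappa(z)$, \ $\mathcal I=\{1,\dots,n\}$;
\item[(b)] $m=n-1$, \ $z=\lambda>0$, \ $q=\lambda+V$, \ $\kappa_0=\lambda^{1/N}$, \ $\mathcal I=\{2,\dots,n\}$.
\end{itemize}
In each case the numbers $\zeta_j/\kappa_0$ are the roots of $\eta^N=(-1)^{m-1}$, and those with $j\in\mathcal I$ are the roots singled out in Lemma~\ref{alg}. So the vector of minors of the solutions $u_j$, $j\in\mathcal I$, multiplied by a suitable constant, is a solution of \eqref{sys} such that
\begin{equation}
{\bf y}(x)=e^{\sigma_m\kappa_0x}\kappa_0^{\nu}\varphi,\qquad x\ll0 .
\label{left}
\end{equation}
The Cauchy--Binet formula and the orthogonality of the vectors ${\bf e}_J$ imply that
\begin{equation}
\langle\kappa_0^{-\nu}{\bf y}(x),\varphi\rangle=e^{\sigma_m\kappa_0x}\det(t_{jl})_{j,l\in\mathcal I},\qquad x\gg0 .
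\label{right}
\end{equation}

\medskip

{\bf 2.3.}
Since $H$ is self-adjoint, $D(z)\ne0$ for $\Im z>0$. We choose the branch of $\log D$ which vanishes at infinity and set
\begin{equation}
\Phi(z)=\log D(z)-\sigma_n\int_\R\big(\varkappa(z+V(x))-\varkappa(z)\big)dx .
\label{Phi}
\end{equation}

\begin{lemma}\label{asym}
Uniformly in $\Im z>0$, we have $\Phi(z)=o(|z|^{-3/2})$ as $|z|\to\infty$ and $\Phi(z)=O(|\log|z||)$ as $z\to0$.
\end{lemma}

\begin{proof}
The second relation holds because $D$ is meromorphic in $\varkappa$.

The operator $(H_0-z)^{-1}$ has the kernel $N^{-1}\varkappa^{1-N}\sum_{j\le n}\eta_je^{-\zeta_j|x-y|}$. Hence the Hilbert--Schmidt norm of $K=V^{1/2}(H_0-z)^{-1}V^{1/2}$ is $O(|z|^{-1+1/N})$, and
\[
\log D(z)=-\Tr K-\tfrac12\Tr K^2+O(|z|^{-3+3/N}).
\]
Here $\Tr K=\sigma_nN^{-1}\varkappa^{1-N}\int V\,dx$. This term cancels in \eqref{Phi}, by Taylor's formula, up to an error $O(|z|^{-2+1/N})$. Further, $\varkappa^{2N-2}\Tr K^2$ is a fixed linear combination of the integrals
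\[
\int_0^\infty e^{-(\zeta_j+\zeta_l)t}\int_\R V(x)V(x+t)\,dx\,dt,\qquad j,l\le n .
\]
We have $\Re(\zeta_j+\zeta_l)\ge0$ and $|\zeta_j+\zeta_l|\ge c|\varkappa|$, so these integrals tend to zero by the Riemann--Lebesgue lemma. Thus $\Phi(z)=o(|z|^{-2+2/N})$, which suffices since $N\ge4$.
\end{proof}

\section{The determinant on the positive half-line}

Here we estimate the function $h(\lambda)=\Re\Phi(\lambda)$, $\lambda>0$. By \eqref{Phi},
\[
h(\lambda)=\log|D(\lambda)|-\cot\frac\pi N\int_\R\big((\lambda+V)^{1/N}-\lambda^{1/N}\big)dx .
\]

\begin{theorem}\label{pos}
For all $\lambda>0$,
\begin{equation}
h(\lambda)\ge c\,\lambda^{-2+1/N}\omega(\lambda)\ge0 .
\label{hpos}
\end{equation}
\end{theorem}

The proof occupies this section. We work in case (b) of subs.~2.2 and put
\[
\sigma=\sigma_{n-1}=\cot(\pi/N),\qquad k=\lambda^{1/N},\qquad\kappa(x)=(\lambda+V(x))^{1/N},
\]
and $P=\det(t_{jl})_{j,l=2}^n$.

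\medskip

{\bf 3.1.}
The matrix in \eqref{sys} now has nonnegative entries. Together with \eqref{left}, this shows that $y_S(x)>0$ for all $S$ and $x$. In particular, $P>0$ by \eqref{right}.

For a step $\alpha=(S\to S')$, let $q_\alpha=\lambda+V$ if $\alpha$ is closing and $q_\alpha=1$ otherwise. Set
\[
\pi_\alpha=\frac{\varphi_S\varphi_{S'}}\sigma,\qquad
\rho_\alpha(x)=q_\alpha\frac{y_{S'}(x)/\varphi_{S'}}{y_S(x)/\varphi_S}.
\]
By \eqref{perron}, the numbers $\pi_\alpha$ form a probability distribution. The steps leaving $S$ have total mass $\varphi_S^2$, and so do the steps entering $S$. The closing steps have total mass $1/N$. Therefore all $y_S$ cancel in the geometric mean:
\begin{equation}
\prod_\alpha\rho_\alpha^{\pi_\alpha}=\kappa,
\qquad\text{whence}\qquad
\delta(x):=\sum_\alpha\pi_\alpha\rho_\alpha(x)-\kappa(x)\ge0 .
\label{amgm}
\end{equation}

Consider the function
\[
Y(x)=\sum_S\varphi_S^2\log\big(k^{-\nu(S)}y_S(x)/\varphi_S\big).
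\]
Equation \eqref{sys} gives $Y'=\sigma\sum_\alpha\pi_\alpha\rho_\alpha=\sigma(\kappa+\delta)$. By \eqref{left}, $Y(x)=\sigma kx$ for $x\ll0$. By \eqref{right} and the concavity of the logarithm, $Y(x)\le\sigma kx+\log P$ for $x\gg0$. It follows that
\begin{equation}
\log P\ge\sigma\int_\R(\kappa-k)\,dx+\sigma\int_\R\delta\,dx .
\label{Pbound}
\end{equation}

\medskip

{\bf 3.2.}
Next we check that $|D(\lambda)|\ge P$. For $z=\lambda$, we have $\zeta_1=-ik$ and $\zeta_{n+1}=ik$. Moreover, $\Re\zeta_j>0$ for $2\le j\le n$ and $\Re\zeta_j<0$ for $j\ge n+2$. Since $P\neq0$, there is a solution $\psi=u_1+\sum_{j=2}^nc_ju_j$ which contains no growing exponentials for $x\gg0$. Up to exponentially decaying terms,
\[
\psi(x)=e^{-ikx}\quad\text{as }x\to-\infty,\qquad
\psi(x)=b_1e^{-ikx}+b_2e^{ikx}\quad\text{as }x\to+\infty .
\]
Performing the same row operation in the determinant \eqref{OY}, we find that $D(\lambda)=b_1P$.

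The coefficient in \eqref{eig} is real, and hence the sum
\[
\sum_{s=0}^{N-1}(-1)^s\psi^{(s)}\,\overline{\psi^{(N-1-s)}}
\]
does not depend on $x$. Its limits at $-\infty$ and $+\infty$ are $N(ik)^{N-1}$ and $N(ik)^{N-1}(|b_1|^2-|b_2|^2)$. Thus $|b_1|\ge1$, and \eqref{Pbound} yields
\begin{equation}
h(\lambda)\ge\sigma\int_\R\delta(x)\,dx .
\label{hdelta}
\end{equation}

\medskip

{\bf 3.3.}
It remains to estimate $\omega(\lambda)$ in terms of $\delta$. The first relation in \eqref{amgm} implies that $\sum_\alpha\pi_\alpha\sqrt{\rho_\alpha}\ge\sqrt\kappa$. Therefore $\sum_\alpha\pi_\alpha(\sqrt{\rho_\alpha}-\sqrt\kappa)^2\le\delta$, and so
\begin{equation}
|\sqrt{\rho_\alpha}-\sqrt\kappa\,|\le C\sqrt\delta\qquad\text{for all }\alpha .
\label{close}
\end{equation}

Fix a step which is not closing and denote its function $\rho_\alpha$ by $\rho$. It is a constant multiple of a quotient $y_{S'}/y_S$, so it is positive and locally Lipschitz. By \eqref{sys} and \eqref{perron}, every logarithmic derivative $y_S'/y_S$ is a linear combination of the $\rho_\alpha$ with constant coefficients whose sum is $\sigma$. Thus $\rho'/\rho$ is such a combination with coefficients of sum zero. Using \eqref{close}, we obtain
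\begin{equation}
|\rho'|/\rho\le C\max_\alpha|\rho_\alpha-\rho|\le C\big(\sqrt{\rho\delta}+\delta\big).
\label{rho}
\end{equation}

Let $F(s)=\min\{(s^N-\lambda)_+,\lambda\}$ for $s>0$, so that $F(\kappa)=V_\lambda$. The function $F$ is constant on $(0,k]$ and on $[2k,\infty)$. Hence \eqref{close} and \eqref{rho} give
\begin{equation}
|F(\rho)-V_\lambda|^2\le C\lambda^2k^{-1}\delta,\qquad
|(F\circ\rho)'|\le C\lambda\big(\sqrt{k\delta}+\delta\big).
\label{F}
\end{equation}
Put $\mu(x)=\int_x^{x+1/k}\delta(y)\,dy$. Since $0\le F\le\lambda$, the second estimate in \eqref{F} and the Schwarz inequality show that, for $0\le t\le1/k$,
\[
|F(\rho(x+t))-F(\rho(x))|\le C\lambda\min\{1,\sqrt{\mu(x)}+\mu(x)\}\le C\lambda\sqrt{\mu(x)} .
\]
We square this estimate and integrate it, using that $\int\mu\,dx=k^{-1}\int\delta\,dx$. Together with the first estimate in \eqref{F}, this gives
\[
\omega(\lambda)\le C\lambda^2k^{-1}\int_\R\delta\,dx .
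\]
In view of \eqref{hdelta}, Theorem~\ref{pos} is proved.

\section{Trace identities}

{\bf 4.1.}
We introduce the notation $p=\gamma+1/N$ and
\[
\Delta_\gamma=\Lc_\gamma\int_\R V^pdx-\sum_j|\lambda_j|^\gamma,
\]
\[
I_\gamma=\int_0^\infty\lambda^{\gamma-1}h(\lambda)\,d\lambda,\qquad
J_\gamma=\int_0^\infty r^{\gamma-1}\Re\Phi(re^{i\pi/(2\gamma)})\,dr .
\]

\begin{proposition}\label{trace}
We have
\begin{equation}
\Delta_{1/2}=-\frac1{2\pi}I_{1/2},\qquad\Delta_{3/2}=\frac3{2\pi}I_{3/2},
\label{tr1}
\end{equation}
and
\begin{equation}
\Delta_\gamma=\frac\gamma\pi\big(|\sin\pi\gamma|\,I_\gamma-|\cos\pi\gamma|\,J_\gamma\big),\qquad1<\gamma<3/2 .
\label{tr2}
\end{equation}
\end{proposition}

\begin{proof}
The function $D$ has no zeros on $(0,\infty)$, by Section~3. On $(-\infty,0)$ it is real and has finitely many zeros, which are the eigenvalues $\lambda_j$ with their multiplicities. Passing above a zero from left to right decreases $\arg D$ by $\pi$ times the multiplicity. Therefore, for almost all $r>0$,
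\[
\Im\Phi(-r)=-\pi\,\#\{j:\lambda_j<-r\}+\int_\R(V-r)_+^{1/N}dx .
\]
Since $\int_0^Vr^{\gamma-1}(V-r)^{1/N}dr=\pi\gamma^{-1}\Lc_\gamma V^p$, it follows that
\begin{equation}
\int_0^\infty r^{\gamma-1}\Im\Phi(-r)\,dr=\frac\pi\gamma\Delta_\gamma .
\label{neg}
\end{equation}

Let $0<\gamma\le3/2$. We integrate $z^{\gamma-1}\Phi(z)$ over the boundary of the sector $0<\arg z<\theta$, $|z|<R$, where $0<\theta\le\pi$. The singularities at zero and at the points $\lambda_j$ are integrable. By Lemma~\ref{asym}, the contribution of the arc tends to zero as $R\to\infty$. Thus
\begin{equation}
\int_0^Rr^{\gamma-1}\Phi(re^{i\theta})\,dr
=e^{-i\gamma\theta}\int_0^R\lambda^{\gamma-1}\Phi(\lambda)\,d\lambda+o(1).
\label{rot}
\end{equation}
Take $\theta=\pi$ and compare the imaginary parts. For $\gamma=1/2$ and $\gamma=3/2$, this gives \eqref{tr1}.

If $\gamma<3/2$, the integral $Z=\int_0^\infty\lambda^{\gamma-1}\Phi(\lambda)\,d\lambda$ converges absolutely, and
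\[
\pi\gamma^{-1}\Delta_\gamma=\Im(e^{-i\pi\gamma}Z)=-\sin(\pi\gamma)\Re Z+\cos(\pi\gamma)\Im Z .
\]
Here $\Re Z=I_\gamma$. Relation \eqref{rot} with $\theta=\pi/(2\gamma)$ shows that $\Im Z=J_\gamma$. For $1<\gamma<3/2$, both $\sin\pi\gamma$ and $\cos\pi\gamma$ are negative, and we arrive at \eqref{tr2}.
\end{proof}

\medskip

{\bf 4.2.}
The first identity in \eqref{tr1} and Theorem~\ref{pos} give the reverse inequality
\[
\sum_j|\lambda_j|^{1/2}\ge\Lc_{1/2}\int_\R V^{1/2+1/N}dx .
\]
By monotone approximation, it extends to all nonnegative $V\in L^1(\R)$. Its constant is sharp in view of the Weyl asymptotics. For $N=2$, see \cite{Sc}.

\section{The determinant in the complex plane}

In this section $5/4\le\gamma\le3/2$, so that $5/4<p\le7/4$. The constants do not depend on $\gamma$ in this range. Our aim is the following estimate.

\begin{theorem}\label{upper}
For $5/4\le\gamma<3/2$, we have $J_\gamma\le CI_\gamma$.
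\end{theorem}

Put $a=(\gamma-1/N)/2$; then $1/2\le a<3/4$. We call a function $w\ge0$ \emph{admissible} if it has compact support and $w^a$ is Lipschitz. In this case $w$ is Lipschitz too. Set
\[
\mathcal G(w)=\int_\R\Big(|(w^a)'|^2+|V^a-w^a|^2\max\{V,w\}^{2/N}\Big)dx .
\]
We shall prove that $J_\gamma\le C\mathcal G(w)$ for all admissible $w$ and that $\inf_w\mathcal G(w)\le CI_\gamma$.

\medskip

{\bf 5.1.}
We begin with a pointwise bound.

\begin{lemma}\label{point}
Let $z=re^{i\theta}$ with $\pi/3\le\theta\le\pi/2$, and let $w$ be admissible. Then $\Re\Phi(z)\le C\int_\R E(x,r)\,dx$, where
\[
E(x,r)=\frac{|w'|^2}{r(r+w)^{1+1/N}}+\frac{\min\{|V-w|,\;|V-w|^2/r\}}{(r+w)^{1-1/N}} .
\]
\end{lemma}

\begin{proof}
We work in case (a) of subs.~2.2 and put $\sigma=\sigma_n$, $\kappa(x)=\varkappa(z+w(x))$. Since $\Re z\ge0$, the numbers $|z+s|$ and $r+s$ are comparable for $s\ge0$.

Let $\bar\nu=\langle\nu\varphi,\varphi\rangle$ and ${\bf v}=\kappa^{\bar\nu-\nu}{\bf y}$. By \eqref{sys} and \eqref{gauge},
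\[
{\bf v}'=(\kappa\A+{\bf M}_1+{\bf M}_2){\bf v},\qquad
{\bf M}_1=(w-V)\kappa^{1-N}\B,\qquad{\bf M}_2=\frac{\kappa'}\kappa(\bar\nu-\nu).
\]
These matrices satisfy
\[
\|{\bf M}_1\|\le C|V-w|(r+w)^{1/N-1},\qquad\|{\bf M}_2\|\le C|w'|(r+w)^{-1},
\]
and, by \eqref{perron} and the choice of $\bar\nu$,
\[
\langle{\bf M}_1\varphi,\varphi\rangle=\sigma N^{-1}(w-V)\kappa^{1-N},\qquad
\langle{\bf M}_2\varphi,\varphi\rangle=0 .
\]

Let $\vartheta=\arg(z+w)\in(0,\pi/2]$. For $j\le n$, the numbers $\Re(\kappa\eta_j)$ are at least $|\kappa|\sin(\vartheta/N)$, and $\eta_{j+n}=-\eta_j$. According to Lemma~\ref{alg}, the Hermitian part of $\kappa\A$ therefore has the largest eigenvalue $\sigma\Re\kappa$, with the eigenvector $\varphi$. This eigenvalue is separated from the others by a gap
\[
g\ge2|\kappa|\sin(\vartheta/N)\ge c\,r(r+w)^{1/N-1}.
\]
Denote by $\tau\in[0,1]$ the norm of the component of ${\bf v}/|{\bf v}|$ orthogonal to $\varphi$. Then
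\[
(\log|{\bf v}|)'\le\sigma\Re\kappa+\Re\langle{\bf M}_1\varphi,\varphi\rangle
+4\big(\|{\bf M}_1\|+\|{\bf M}_2\|\big)\tau-g\tau^2 .
\]
The sum of the last two terms does not exceed
\[
C\min\{\|{\bf M}_1\|,\|{\bf M}_1\|^2/g\}+C\|{\bf M}_2\|^2/g\le CE(x,r).
\]

Next we observe that
\begin{equation}
\big|\varkappa(z+V)-\kappa-N^{-1}(w-V)\kappa^{1-N}\big|\le CE(x,r).
\label{taylor}
\end{equation}
Indeed, if $|V-w|\le(r+w)/2$, then Taylor's formula bounds the left-hand side by $C|V-w|^2(r+w)^{1/N-2}$. Otherwise each of its three terms is at most $C|V-w|(r+w)^{1/N-1}$, and $|V-w|\le2|V-w|^2/r$.

Combining these estimates, we get
\[
(\log|{\bf v}|)'\le\sigma\Re\varkappa(z+V)+CE(x,r).
\]
With $\kappa_0=\varkappa(z)$, relations \eqref{OY}, \eqref{left} and \eqref{right} show that
\[
|{\bf v}(x)|=|\kappa_0^{\bar\nu}e^{\sigma\kappa_0x}|\quad\text{for }x\ll0,\qquad
|{\bf v}(x)|\ge|\kappa_0^{\bar\nu}e^{\sigma\kappa_0x}D(z)|\quad\text{for }x\gg0 .
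\]
It remains to integrate over $x$ and to use definition \eqref{Phi}.
\end{proof}

\begin{lemma}\label{JG}
For $\gamma<3/2$ and every admissible $w$, we have $J_\gamma\le C\mathcal G(w)$.
\end{lemma}

\begin{proof}
Lemma~\ref{point} applies with $\theta=\pi/(2\gamma)$, so it suffices to estimate the integral $\int_0^\infty r^{\gamma-1}E(x,r)\,dr$. Since $w'=0$ almost everywhere on the set where $w=0$, the first term of $E$ contributes at most
\[
C|w'|^2w^{\gamma-2-1/N}\le C|(w^a)'|^2 .
\]
Put $s=|V-w|$ and $m_0=\max\{V,w\}$. The contribution of the second term is bounded by each of the expressions
\[
s^2\int_0^\infty r^{\gamma-2}(r+w)^{1/N-1}dr\le Cs^2w^{p-2},\qquad
\int_0^\infty r^{p-2}\min\{s,s^2/r\}\,dr\le Cs^p .
\]
Since $m_0\le2\max\{w,s\}$, it is at most $Cs^2m_0^{p-2}$. Finally, we use that $s\le a^{-1}m_0^{1-a}|V^a-w^a|$ and $p-2a=2/N$.
\end{proof}

\medskip

{\bf 5.2.}
Now we choose $w$. It is obtained by averaging $V$ over intervals whose length depends on the size of $V$.

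\begin{lemma}\label{GI}
The infimum of $\mathcal G(w)$ over admissible $w$ does not exceed $CI_\gamma$.
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$ and $s\ge0$, put
\[
G_j(s)=\min\{2^{(j-1)(a-1)}s,\;s^a,\;2^{ja}\}.
\]
Then $G_j(s)\le s^a$, with equality for $2^{j-1}\le s\le2^j$. The function $G_j$ is constant for $s\ge2^j$ and has the Lipschitz constant $2^{(j-1)(a-1)}$. Set
\[
g_j=G_j(V),\qquad\ell_j=2^{-(j+1)/N},\qquad
f_j(x)=\ell_j^{-1}\int_0^{\ell_j}g_j(x+t)\,dt .
\]

Let $2^j\le\lambda\le2^{j+1}$. Then $g_j=G_j(V_\lambda)$ and $\ell_j\le\lambda^{-1/N}$. By Theorem~\ref{pos}, for $0\le t\le\ell_j$ we have, in the norm of $L^2(\R)$,
\[
\|g_j(\cdot+t)-g_j\|^2\le C2^{2j(a-1)}\omega(\lambda)\le C2^{j(\gamma-2/N)}h(\lambda).
\]
Observe that $f_j'=\ell_j^{-1}\big(g_j(\cdot+\ell_j)-g_j\big)$. Averaging over $\lambda$, we obtain
\begin{equation}
\|f_j'\|^2+2^{2j/N}\|f_j-g_j\|^2\le C\int_{2^j}^{2^{j+1}}\lambda^{\gamma-1}h(\lambda)\,d\lambda .
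\label{dyad}
\end{equation}

Take an integer $M\ge1$ with $2^M\ge\sup V$, and put
\[
f=\max_{|j|\le M}f_j,\qquad w=f^{1/a}.
\]
The function $w$ is admissible, and $|f'|^2\le\sum_j|f_j'|^2$ almost everywhere. To estimate the second term in $\mathcal G(w)$ at a point $x$, we distinguish three cases.

If $f\ge V^a$, choose $j$ with $f=f_j$. Then $0\le f-V^a\le f_j-g_j$ and $\max\{V,w\}=w\le2^j$.

If $f<V^a$ and $V>2^{-M}$, choose $j$ with $2^{j-1}<V\le2^j$. Then $0\le V^a-f\le g_j-f_j$ and $\max\{V,w\}=V\le2^j$.

If $f<V^a$ and $V\le2^{-M}$, then $x\in\operatorname{supp}V$ and the term in question is at most $V^p\le2^{-Mp}$.

Summing \eqref{dyad} over $j$, we conclude that
\[
\mathcal G(w)\le CI_\gamma+2^{-Mp}\,|\operatorname{supp}V| .
\]
The lemma follows by letting $M\to\infty$.
\end{proof}

Theorem~\ref{upper} is the combination of Lemmas \ref{JG} and \ref{GI}.

\section{The critical exponent}

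{\bf 6.1.}
Let us prove Theorem~\ref{main}. Let $C_0$ be the constant from Theorem~\ref{upper}. Choose $\gamma_N\in[5/4,3/2)$ so that
\[
|\sin\pi\gamma|-C_0|\cos\pi\gamma|\ge1/2\qquad\text{for }\gamma_N\le\gamma\le3/2 .
\]
Suppose first that $V$ is bounded and has compact support. For these $\gamma$, Proposition~\ref{trace} and Theorems \ref{upper} and \ref{pos} give
\[
\Delta_\gamma\ge\frac\gamma{2\pi}I_\gamma\ge c_N\,\mathcal E_\gamma(V).
\]
This is inequality \eqref{LTr}.

For a general nonnegative $V\in L^p(\R)$, we apply this result to the functions $\min\{V,R\}\chi_{(-R,R)}$. They increase to $V$ and converge to it in $L^p$ as $R\to\infty$. Since $p>1$, the corresponding quadratic forms converge uniformly on bounded sets of the Sobolev space $H^n(\R)$. Hence every negative eigenvalue converges, by the minimax principle. Both terms on the left-hand side of \eqref{LTr} are now handled by Fatou's lemma.

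For larger exponents we use the argument of \cite{AL}. Suppose that \eqref{LT} holds for an exponent $\gamma_0$, and let $\gamma>\gamma_0$. Since $H+t\ge H_0-(V-t)_+$, we have
\[
\sum_j(|\lambda_j|-t)_+^{\gamma_0}\le\frac1{2\pi}\iint\big(V(x)-\xi^N-t\big)_+^{\gamma_0}d\xi\,dx,\qquad t>0 .
\]
Integrating this inequality against $t^{\gamma-\gamma_0-1}dt$, we get \eqref{LT} for the exponent $\gamma$. This completes the proof of Theorem~\ref{main}.

\medskip

{\bf 6.2.}
Let us prove Theorem~\ref{lower}. As $\gamma$ increases from $1$ to $\infty$, the left-hand side of \eqref{star} decreases strictly from $+\infty$ to $0$. The right-hand side is positive and increasing. So the root $\gamma_*(N)$ exists and is unique. By the last paragraph of subs.~6.1, it suffices to show that \eqref{LT} with $\gamma>1$ implies $\gamma\ge\gamma_*(N)$.

Let $V(x)=1+2\varepsilon\cos2x$ on $[0,\pi M]$ and $V=0$ elsewhere, where $0<\varepsilon<1/2$ and $M$ is a large integer. The Dirichlet form domain on $[0,\pi M]$ is contained in $H^n(\R)$ and has codimension $n$ in the periodic form domain. Therefore $\sum|\lambda_j|^\gamma$ is at least the same sum for the periodic problem, minus $n2^\gamma$.

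The periodic operator is the direct sum of its restrictions to the spaces spanned by $e^{i(\xi+2l)x}$, $l\in\mathbb Z$, where $\xi\in(2/M)\mathbb Z\cap(-1,1]$. Put $d(\xi)=(2+\xi)^N-\xi^N$ and fix $0<b<1$. For $|\xi|\le b$, the trial function
\[
e^{i\xi x}\Big(1+\frac{\varepsilon e^{2ix}}{d(\xi)}+\frac{\varepsilon e^{-2ix}}{d(-\xi)}\Big)
\]
has the Rayleigh quotient
\[
\xi^N-1-\varepsilon^2\big(d(\xi)^{-1}+d(-\xi)^{-1}\big)+O(\varepsilon^4),
\]
uniformly in $\xi$. For the remaining $\xi$, we use the trial function $e^{i\xi x}$. Dividing \eqref{LT} by $\pi M$ and letting $M\to\infty$, we find that
\[
\Lc_\gamma+\frac{\gamma\varepsilon^2}\pi\int_{-b}^b\frac{(1-\xi^N)^{\gamma-1}}{d(\xi)}\,d\xi
\le\Lc_\gamma\big(1+p(p-1)\varepsilon^2\big)+O(\varepsilon^3).
\]
Now let $\varepsilon\to0$ and then $b\to1$. The number $\pi\gamma^{-1}p(p-1)\Lc_\gamma$ equals the right-hand side of \eqref{star}. Hence the left-hand side of \eqref{star} does not exceed the right-hand side, that is, $\gamma\ge\gamma_*(N)$.

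\medskip

{\bf 6.3.}
Finally, we consider the two special cases. Put $\beta=\gamma-1$ and let $B$ denote the beta function. For $N=2$, the two sides of \eqref{star} are $B(1/2,\beta)/4$ and $\beta B(1/2,\beta)/2$. Thus $\gamma_*(2)=3/2$.

For $N=4$, we have
\[
\frac8{d(\xi)}=\frac1{1+\xi}-\frac{1+\xi}{1+(1+\xi)^2}.
\]
It follows that the difference of the two sides of \eqref{star}, multiplied by $16$, equals
\[
(1-4\beta)B(1/4,\beta)+B(3/4,\beta)-2\int_0^1(1-\xi^4)^\beta\,\frac{4-2\xi^2}{4+\xi^4}\,d\xi .
\]
The last integral is at most $\int_0^1(1-\xi^2/2)\,d\xi=5/6$, and $B(3/4,\beta)\ge1/\beta$. The logarithmic convexity of $\Gamma$ gives $B(1/4,\beta)\le4+1/\beta$. For $\beta=3/10$, the whole expression is therefore at least
\[
-\frac{22}{15}+\frac{10}3-\frac53=\frac15>0 .
\]
Hence $\gamma_*(4)>13/10$, and Theorem~\ref{lower} is proved.

\end{document}
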